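# Poincaré–Einstein fillings of all circle-invariant conformal classes on the three-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every conformal class on $S^3$ with a nonzero conformal Killing field is the conformal infinity of a Poincaré–Einstein metric on the four-ball. No smallness, self-duality or sign of the Yamabe constant is assumed. The same proof shows that every metric on $S^2$ is the spatial conformal infinity of a globally static vacuum space-time with negative cosmological constant. There are two main ingredients: a boundary estimate that holds for all Poincaré–Einstein four-manifolds, and a "topological censorship" argument that excludes cusps. We also fill every orientable conformal three-manifold of positive Yamabe type by an orbifold, and thereby determine the Yamabe invariant of every closed orientable three-manifold.

## 1. Introduction

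Let $\bar X$ be a compact connected four-manifold with interior $X$ and boundary $M$. A metric $g$ on $X$ is *Poincaré–Einstein* (PE) if $\mathrm{Ric}_g=-3g$ and $x^2g$ extends to a smooth metric on $\bar X$, where $x$ is a boundary defining function. The induced conformal class on $M$ is the *conformal infinity*. We say that $g$ *fills* this class, and any metric $h$ in it. Each such $h$ determines a normal form near $M$,

$$g=x^{-2}(dx^2+h_x),\qquad h_x=h-x^2P_h+x^3h^{(3)}+\cdots, \tag{1.1}$$

where $P_h$ is the Schouten tensor [FG]. The Weyl tensor satisfies $|W|_g=O(x^3)$.

The basic problem is to decide which conformal classes can be filled, above all on $S^3=\partial B^4$. We write $\mathcal Y(M,[h])$ for the Yamabe constant, $\sigma(M)=\sup_{[h]}\mathcal Y(M,[h])$ for the Yamabe invariant, and $\mathcal Y_0=\sigma(S^3)=6(2\pi^2)^{2/3}$.

### Previous results

*Perturbation.* Graham and Lee [GL] filled all classes near the round one. See [B1, Le, MP] for further perturbation and gluing theorems.

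*Positive Yamabe type.* Anderson [A2] introduced a degree theory, stated existence on $B^4$ for classes of nonnegative scalar curvature, and identified cusp formation as the obstruction for other classes. Following the compactness theory of Chang and Ge [CG1, CG2], Loren [Lo] and Mazurowski, Wang, Yao and Zhou [MWYZ] recently gave proofs of existence on $B^4$ for all classes of positive Yamabe type. Their fillings are equivariant under finite groups acting freely on $S^3$, which gives $\sigma(S^3/\Gamma)=|\Gamma|^{-2/3}\mathcal Y_0$ (for lens spaces in [MWYZ]). Anderson, Chruściel and Delay [ACD] treated static fillings with boundary of nonnegative scalar curvature.

*No sign condition.* Here the known fillings of $B^4$ come from special geometry, or from perturbing and gluing. Pedersen [Pe] and Hitchin [Hi] filled the left-invariant classes. Chang and Liu [CL], building on Li and Liu [LL], solved the $SU(\infty)$-Toda equation and obtained anti-self-dual fillings of Hopf-invariant classes $[\eta^2+e^\psi g_{S^2}]$. In their theorem $\psi$ is free subject to an integral constraint, but the connection $\eta$ is determined by the solution and cannot be prescribed.

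### New results

**Theorem A.** *Let $(\bar X,G)$ be one of the following:*

1. *$\bar B^4$, with any closed subgroup $G\subset O(4)$ of positive dimension;*
2. *$S^1\times\bar B^3$, with $G=SO(2)$ or $O(2)$ acting on the first factor.*

*Then every smooth $G$-invariant conformal class on $\partial\bar X$ is the conformal infinity of a $G$-invariant PE metric on $X$. The invariant fillings of a compact set of boundary metrics form a compact set modulo diffeomorphisms.*

*In particular, every conformal class on $S^3$ with a nonzero conformal Killing field has a PE filling on $B^4$.*

**Corollary.** *For every smooth metric $\gamma$ on $S^2$ there is a conformally compact static solution $-V^2dT^2+q$ of $\mathrm{Ric}=-3g$ on $\mathbb R\times B^3$, with $V>0$ and conformal infinity $[-dT^2+\gamma]$.*

The first ingredient needs neither symmetry nor positivity.

**Theorem B.** *Let $\mathcal H$ be a $C^\infty$-compact set of metrics on a closed three-manifold $M$. There are constants $\delta>0$ and $C_k$, depending only on $\mathcal H$, with the following property. For every PE four-manifold, of any topology, that fills some $h\in\mathcal H$, the normal form (1.1) holds on $[0,\delta]\times M$, with*
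$$\tfrac12h\le h_x\le 2h,\qquad \|h_x\|_{C^k([0,\delta]\times M)}\le C_k\quad\text{for all }k.$$

Thus the Neumann datum $h^{(3)}$ is bounded, and the renormalized volume is bounded below, in terms of $h$ alone. Boundary control on a fixed manifold is stated in [A2], with a different argument that goes through an extension theorem for boundary Killing fields. We use neither that argument nor that theorem.

**Theorem C.** *Let $N$ be a closed connected orientable three-manifold that admits positive scalar curvature. Every conformal class of positive Yamabe type on $N$ is the conformal infinity of a PE orbifold, namely the quotient of a PE manifold by a finite group. If $n$ is the largest order of a finite subgroup of $\pi_1N$, then*
$$\sigma(N)=n^{-2/3}\,\mathcal Y_0 .$$

This formula was known for $n\le2$ [Ko, BN, AN] and for spherical space forms [Lo]. When $N$ admits no positive scalar curvature, $\sigma(N)$ is known from Perelman's work; see [AIL].

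We do not prove uniqueness of fillings. Existence for classes on $S^3$ of negative Yamabe type without continuous symmetry remains open.

### Method

Theorem B combines the boundary function of Dutta–Javaheri and Li–Qing–Shi [DJ, LQS] with Aubin's sharp Sobolev inequality, which does not see the sign of the Yamabe constant. The Euclidean Sobolev inequality is used in a related way in the Liouville theorems of [CG2, Lo, MWYZ].

After Theorem B, compactness can fail only through cusps. Cusps do occur for other boundaries [A2], and positive Yamabe type is the usual way to exclude them. Our substitute is the observation that the orbit space of an Einstein metric with circle symmetry satisfies the static null energy condition: in Riemannian signature the twist has the favorable sign. As in topological censorship [GSWW], a cusp must then be enclosed by spheres. We show that these spheres are hyperbolic wherever they are not collapsed, which is impossible.

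## 2. The boundary estimate

Fix a PE manifold $(X,g)$ filling $h$. Extend $x$ to all of $X$ by setting $x(p)=\epsilon\exp d(p,\{x=\epsilon\})$ outside $\{x<\epsilon\}$. This is independent of small $\epsilon$, and $\log x$ is 1-Lipschitz. Replacing $h$ by $\lambda^{-2}h$ replaces $x$ by $x/\lambda$. Put
$$\Theta(p)=\lim_{r\to\infty}\frac{\operatorname{vol}B(p,r)}{\operatorname{vol}B_{\mathbb H^4}(r)} .$$
By Bishop–Gromov, the ratio lies in $[\Theta(p),1]$ for every $r$.

The first lemma is due to [DJ, LQS]. The proof follows [MWYZ].

**Lemma 2.1.** *For each $p\in X$ there is a positive Lipschitz function $\phi=\phi_p$ on $M$ with*
$$-8\Delta_h\phi+R_h\phi\le6\phi^5\ \text{ weakly},\qquad \int_M\phi^6=2\pi^2\Theta(p),\qquad \max\phi^2=\frac2{x(p)} . \tag{2.1}$$

*Proof.* Let $d=d(p,\cdot)$ and $u=d+\log x$. Constants in this proof may depend on $g$ and $p$.

Near $M$ the level sets of $x$ have principal curvatures $1+O(x^2)$. So once a minimizing geodesic from $p$ enters a small collar, its angle $\alpha$ with $-\nabla x$ is at most $\pi/2$ and satisfies $\sin\alpha=O(x)$. Hence the tangential derivatives of $u$ are bounded and $0\le\partial_xu\le Cx$. Thus $\Phi=(2e^{-u})^{1/2}$ is Lipschitz up to $M$. Set $\phi=\Phi|_M$.

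We have $\min_{\{x=\epsilon\}}u=\log x(p)$, which gives the third assertion. The ball $B(p,r)=\{x>e^{u-r}\}$ has volume $(\frac13+o(1))e^{3r}\int_Me^{-3u}$, which gives the second.

Laplacian comparison gives $\Delta_ge^{-d/2}\ge(\frac14-\frac32\coth d)e^{-d/2}$ weakly. Substitute $e^{-d/2}=(x/2)^{1/2}\Phi$ and $dv_{h_x}=(1-\frac18R_hx^2+O(x^3))dv_h$. The result is
$$x\partial_x(x^{-1}\partial_x\Phi)+\Delta_{h_x}\Phi-\tfrac18R_h\Phi+\tfrac34\Phi^5\ge-Cx .$$
Pair this with a nonnegative test function on $M$ and average over $[\epsilon^2,\epsilon]$ with respect to $dx/x$. Since $x^{-1}\partial_x\Phi$ is bounded, the first term disappears as $\epsilon\to0$. ∎

Testing (2.1) against $\phi$ gives
$$\mathcal Y(M,[h])\le\mathcal Y_0\,\Theta(p)^{2/3}. \tag{2.2}$$
This says nothing when $\mathcal Y\le0$. The next lemma holds regardless of sign.

**Lemma 2.2.** *As $x(p)\to0$, we have $\Theta(p)\to1$ and $|W|(p)\to0$, uniformly over all fillings of all $h\in\mathcal H$.*

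*Proof.* Suppose $\Theta(p)\le1-\epsilon$. By Aubin's inequality [Au], for each $\epsilon'>0$ there is a constant $B$, uniform on $\mathcal H$, with
$$\mathcal Y_0\|f\|_6^2\le8(1+\epsilon')\|\nabla f\|_2^2+B\|f\|_2^2 .$$
Let $1<a<3$ and $f=\phi^a$. Testing (2.1) against $\phi^{2a-1}$ and using Hölder's inequality gives
$$8\,\frac{2a-1}{a^2}\|\nabla f\|_2^2\le\mathcal Y_0\,\Theta(p)^{2/3}\|f\|_6^2+C\|f\|_2^2 .$$
The norm $\|f\|_2$ is bounded because $\|\phi\|_6$ is. If $a-1$ and $\epsilon'$ are small in terms of $\epsilon$, the two inequalities bound $\|\phi\|_{6a}$.

So the potential $6\phi^4$ is bounded in $L^{3a/2}$, and $3a/2>3/2$. Moser iteration bounds $\max\phi$. By (2.1), $x(p)\ge c(\epsilon,\mathcal H)>0$. This proves the first claim.

If $x(p_i)\to0$, then $\Theta\to1$ uniformly on $B(p_i,1)$. By [A1] the harmonic radius at $p_i$ is bounded below, so a subsequence of the metrics converges smoothly near $p_i$. Equality holds in Bishop's inequality for the limit, which is therefore hyperbolic. ∎

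**Lemma 2.3.** *Suppose $|W|\le x^{5/2}$ on $\{x\le1\}$. Then the conclusions of Theorem B hold on some $[0,c]\times M$, and $|W|\le Cx^3$ there. The constants depend only on a lower bound for the injectivity radius of $h$ and on bounds for its curvature and the derivatives of its curvature.*

*Proof.* Continuing the normal geodesics extends the collar coordinates to a map $\Psi:(0,1]\times M\to X$ with $x\circ\Psi\le x$. Up to the first focal point, put
$$\bar g=x^2\Psi^*g=dx^2+h_x,\qquad U=x^{-1}W_{\bar g}.$$
The tensor $U$ is smooth up to $x=0$, and $|U|_{\bar g}=x^{-3}|W|_g\le x^{-1/2}$. The Schouten tensor of $\bar g$ is $\Pi=-x^{-1}\bar\nabla^2x$.

Take a local orthonormal coframe $\vartheta^i$ of $h$ and extend it by $\bar g$-parallel transport along $e_0=\partial_x$. Let $\varpi_{ij}$ be the tangential connection forms. In this frame the Riccati equation and the structure equations read
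$$\partial_x\Pi_{ij}=x(\Pi^2)_{ij}+U_{i00j},\qquad \partial_x\vartheta^i=-x\Pi_{ij}\vartheta^j,\qquad \partial_x\varpi_{ij}=\pm xU_{ij0k}\vartheta^k. \tag{2.3}$$
The initial data are determined by $h$. Since $x^{-1/2}$ is integrable, there is a uniform $c>0$ such that, for $x\le 2c$, the quantities $\Pi$ and $\varpi$ are bounded and $\vartheta=\vartheta|_{x=0}+O(x^2)$. In particular there are no focal points in this range.

The Bianchi identity for $g$ is equivalent to
$$\bar\nabla^aU_{abcd}=0 . \tag{2.4}$$
Split $U$ into its components $U^e=(U_{i00j})$ and $U^o=(U_{0ijk})$. By the Codazzi equation, $U^o|_{x=0}$ is the Cotton tensor of $h$, up to sign.

Regard $U^e$ and $U^o$ as trace-free symmetric $3\times3$ matrices. With coefficients frozen, (2.4) becomes
$$\partial_xU^e=\operatorname{curl}U^o,\qquad\partial_xU^o=\operatorname{curl}U^e,\qquad\operatorname{div}U^e=\operatorname{div}U^o=0 .$$
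These equations make $U$ harmonic, with Dirichlet data for $U^o$ and Neumann data for $U^e$. So (2.4) with prescribed $U^o$ is an overdetermined elliptic boundary problem, and the usual $W^{1,s}$ and Schauder estimates apply.

On small half-balls its leading coefficients have small oscillation and its other coefficients are bounded. Also $U$ is bounded in $L^1$. Hence $U$ is bounded in $W^{1,5}$, and so in $C^{\alpha}$ with $\alpha=1/5$.

If $U$ is bounded in $C^{k,\alpha}$, then (2.3) bounds $\Pi,\vartheta,\varpi$ in $C^{k,\alpha}$, and (2.4) then bounds $U$ in $C^{k+1,\alpha}$. Induction gives all the estimates for $\Psi^*g$.

It remains to see that $\Psi$ is injective. Shrink $c$ so that the level sets of $x$ are strictly convex for $\Psi^*g$. Suppose that some normal geodesic stops minimizing the distance to $\{x=\epsilon\}$ at a parameter $x_*\le c$, and take $x_*$ least. As there are no focal points, two different normal geodesics reach the same point at $x_*$. Near that point, the two corresponding sheets of $\Psi(\{x<x_*\})$ are disjoint. But each is the exterior of a strictly convex hypersurface through the point, and two such exteriors always meet. ∎

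**Proof of Theorem B.** By Lemma 2.2, choose $\delta_0$ with $|W|\le1$ on $\{x\le\delta_0\}$. Put
$$\Lambda=\max_{\{x\le\delta_0\}}x^{-5/2}|W|.$$
It suffices to bound $\Lambda$, since Lemma 2.3 then applies after a fixed rescaling of $h$.

Suppose $\Lambda_i\to\infty$ for a sequence of fillings, with the maxima attained at $p_i$. Then $x(p_i)\to0$, so $|W|(p_i)\to0$ by Lemma 2.2. Rescale the boundary metrics so that $x$ becomes $x'=\Lambda_i^{2/5}x$. The rescaled boundary metrics have uniformly bounded geometry.

Now $|W|\le (x')^{5/2}$ on $\{x'\le1\}$, with equality at $p_i$. Hence $x'(p_i)\to0$. This contradicts the bound $|W|\le C(x')^3$ of Lemma 2.3. ∎

## 3. Compactness and continuation

In this section $\bar X=(\mathbb H^4\cup\Omega)/\Gamma$. Here $\Gamma$ is a torsion-free, orientation-preserving, convex cocompact group, possibly trivial, whose domain of discontinuity $\Omega$ is nonempty and connected. Thus $\pi_1M\to\pi_1\bar X$ is onto. Let $g_0$ be the hyperbolic metric and $G$ a compact group of isometries of $g_0$.

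Let $\mathcal E$ be the space of $G$-invariant pairs $(h,g)$, with $g$ a PE metric on $X$ filling $h$, modulo equivariant diffeomorphisms fixing $M$ pointwise. It carries the topology of smooth convergence of compactifications. An isometry between fillings that fixes $M$ is determined by (1.1), so it is unique and automatically equivariant. Such isometries subconverge when the metrics converge, so $\mathcal E$ is Hausdorff.

Choose $\delta$ so that Theorem B holds up to $2\delta$ and $\{x=\delta\}$ is strictly convex.

**Proposition 3.1.** *Let $(h_i,g_i)\in\mathcal E$ with $h_i\to h$ smoothly, and let $Z_i=\{x\ge\delta\}\subset(X,g_i)$. After passing to a subsequence, one of the following holds.*

1. *The sequence converges in $\mathcal E$.*
2. *There is a complete noncompact Einstein $G$-manifold $(Z,g)$ with boundary $\{\delta\}\times M$, finite volume and finite $\int|W|^2$. An exhaustion of $Z$ embeds equivariantly in the $Z_i$, by the identity near the boundary, so that $g_i\to g$ smoothly on compact sets.*

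In the second case we call $Z$ a *cusp limit over $h$*.

*Proof.* The Chern–Gauss–Bonnet formula expresses $8\pi^2\chi(X)$ as $\int_{Z_i}(6+\frac14|W|^2)$ plus a boundary term, which Theorem B bounds. So the volume and the $L^2$ curvature of $Z_i$ are bounded. By Bishop–Gromov, the region $\{\delta\le x\le L\}$ is uniformly noncollapsed for each $L$.

We show that the curvature is bounded on this region, by an argument of the kind used in [CG1]. Otherwise, blowing up gives a nonflat Ricci-flat ALE space [BKN]. It has finite fundamental group, and a compact core $N_0$ with boundary $S^3/\Gamma_0$. The core embeds in $X$. Since $\Gamma$ is torsion-free, the embedding lifts to $\mathbb H^4\subset S^4$.

By Mayer–Vietoris, $\chi(N_0)=1$ and $\operatorname{sign}(N_0)=0$. By Hantzsche's theorem [Ha], $H_1(S^3/\Gamma_0)\cong A\oplus A$ for some group $A$. The group $\Gamma_0$ is nontrivial, by Bishop's inequality. The classification of spherical space forms then leaves only groups conjugate in $O(4)$ to subgroups of $SU(2)$ of type $D_r$ with $r\ge4$ even, or of type $E_r$ with $r=8$.

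Every oriented Ricci-flat ALE space with this end satisfies
$$|\operatorname{sign}-\eta_0|\le\tfrac23\big(\chi-|\Gamma_0|^{-1}\big),$$
where $\eta_0$ depends only on the oriented end [Nk]. Apply this both to $N_0$ and to Kronheimer's space [Kr], which has $\chi=r+1$ and $|\operatorname{sign}|=r$. Adding gives $r<\frac23(r+2)$, that is, $r<4$. This is a contradiction.

Cheeger–Gromov compactness now gives a smooth limit. The $G$-actions converge because they are fixed on the collar, and the usual center-of-mass averaging makes the embeddings equivariant. The two cases correspond to $\max x$ being bounded or unbounded. ∎

**Lemma 3.2.** *Suppose $g_0$ fills a metric $h_0$ of positive scalar curvature. Then $g_0$ is the only PE metric on $X$ filling $h_0$, up to diffeomorphisms fixing $M$.*

*Proof.* The group $\Gamma$ is residually finite. Choose a tower of finite normal covers $X_k\to X$ converging to the universal cover, and let $M_k=\partial X_k$. We claim that $\mathcal Y_k=\mathcal Y(M_k,[h_0])$ tends to $\mathcal Y_0$.

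Suppose instead that $\mathcal Y_k\to\mathcal Y_\infty<\mathcal Y_0$ along a subsequence. Let $u_k$ be positive Yamabe minimizers with $\|u_k\|_6=1$. They are bounded in $H^1$ because $R_{h_0}>0$, and bounded in $L^\infty$ by the argument of Lemma 2.2. At a maximum point, $\mathcal Y_ku_k^4\ge\min R_{h_0}$.

Centered at these points, the $u_k$ subconverge to a nonzero $u\in H^1(\Omega,h_0)$ with $\|u\|_6\le1$ and $-8\Delta u+Ru=\mathcal Y_\infty u^5$. Its Yamabe quotient is at most $\mathcal Y_\infty$. Since $(\Omega,h_0)$ is complete and conformal to a domain in $S^3$, this contradicts the sharp Sobolev inequality. The claim follows.

Now let $g$ fill $h_0$. Applying (2.2) on $X_k$ shows that balls in the universal cover of $(X,g)$ have hyperbolic volume. So $g$ is hyperbolic. By (2.3) with $U=0$, the metrics $g$ and $g_0$ have the same normal form. The resulting isometry of collars lifts to a connected open subset of $\mathbb H^4$. It therefore extends to a global isometry that commutes with the deck transformations. ∎

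The next step is the degree argument of [A2]; equivariant versions appear in [Lo, MWYZ].

**Proposition 3.3.** *Let $h_\lambda$, $0\le\lambda\le1$, be a smooth path of $G$-invariant metrics, with $h_0$ as in Lemma 3.2. If there is no cusp limit over any $h_\lambda$, then $h_1$ has a $G$-invariant PE filling on $X$.*

*Proof.* We use the standard local theory [GL, B1, Le, A3]. Let $(h,g)\in\mathcal E$, and let $h_s$ be a finite-dimensional family of boundary metrics through $h$. Modify the first two terms of (1.1) to get metrics $g_s$ through $g$ with $|\mathrm{Ric}+3g_s|=O(x^3)$.

The fillings of $h_s$ near $g$, modulo diffeomorphisms, correspond to the small zeros $k\in x^{5/2}C^{2,\alpha}$ of the Bianchi-gauged Einstein operator $\mathcal F(s,k)$, evaluated at $g_s+k$. These zeros have smooth compactifications by [CDLS], and the two topologies agree by Theorem B. The derivative $D_k\mathcal F$ is Fredholm of index zero. Its kernel and cokernel are both the $L^2$ kernel $\mathcal K_g$ of $\Delta_L+6$, where $\Delta_L$ is the Lichnerowicz Laplacian. This space consists of transverse-traceless tensors, and $\mathcal K_{g_0}=0$. All of this restricts to $G$-invariant tensors.

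Boundary variations span the cokernel [A3]. We recall why, in order to check equivariance. Each $\kappa\in\mathcal K_g$ has an expansion $\kappa=x^{-2}(x^3\kappa_3+\cdots)$ by [Mz]. Green's formula shows that the pairing of $\kappa$ with $D_s\mathcal F(\dot h)$ is a nonzero multiple of $\int_M\langle\dot h,\kappa_3\rangle$.

Suppose $\kappa_3=0$. Biquard's unique continuation theorem [B2, Théorème 2] gives $\kappa=\mathcal L_\xi g$ near $M$, for a decaying vector field $\xi$. By analyticity and the surjectivity of $\pi_1M\to\pi_1\bar X$, this field extends to $X$. The gauge condition gives $\nabla^*\nabla\xi+3\xi=0$, so $\xi=0$ and $\kappa=0$. Hence a nonzero invariant $\kappa$ pairs nontrivially with the invariant variation $\dot h=\kappa_3$.

By Proposition 3.1, the part of $\mathcal E$ over the path is compact. So there are finitely many invariant tensors $b_1,\dots,b_l$ that span the cokernel throughout a finite cover of this set by charts. Consider the boundary metrics $h_\lambda+\sum s_ab_a$.

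For small $|s|$, Proposition 3.1 shows that their fillings form a compact set covered by these charts. It also shows, with Lemma 3.2 and $\mathcal K_{g_0}=0$, that there is exactly one filling for each $\lambda$ near $0$. If $h_1$ had no filling, there would be none for $\lambda$ near $1$.

Apply Sard's theorem in each chart. For a generic small $s$, the fillings over $0\le\lambda\le1$ then form a compact topological one-manifold with exactly one boundary point. This is impossible. ∎

## 4. Circle symmetry excludes cusps

**Theorem 4.1.** *For $(\bar X,G)$ as in Theorem A, there are no cusp limits.*

Suppose that $Z$ is one. Fix a circle in $G$, with generator $K$ of period $2\pi$. It acts either by rotating the first factor of $S^1\times\bar B^3$, or on $\bar B^4\subset\mathbb C^2$ with coprime weights. We use the following features of these actions on $Z_i\cong\bar X$.

- The orbit space is a three-ball.
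- The fixed set is empty, a point, or a disc meeting the boundary.
- Exceptional orbits occur only when the fixed set is a point. They project to at most two arcs, each joining that point to the boundary.

Let $m$ be a common multiple of the orders of the finite isotropy groups.

Away from the fixed set, write
$$g=q+V^2\eta^2,\qquad V=|K|,\qquad\eta(K)=1.$$
Here $q$ is a metric on the quotient, an oriented three-orbifold whose local groups are cyclic groups of rotations. Put $F=d\eta$ and $\tau=\frac12V\star_qF$. The Einstein equation becomes
$$\Delta_qV=(3+2|\tau|^2)V,\qquad \mathrm{Ric}_q=\frac{\nabla^2V}{V}-3q+2(|\tau|^2q-\tau\otimes\tau),\qquad d(V^2\tau)=0. \tag{4.1}$$
Local constructions on the quotient are always made in uniformizing charts.

### 4.1. The quotient has bounded curvature at infinity

The $\epsilon$-regularity theorem of Cheeger and Tian [CT, Theorem 0.8] says the following. If a unit ball in an Einstein four-manifold with $|\mathrm{Ric}|\le3$ has sufficiently small $\int|\mathrm{Rm}|^2$, then the curvature is bounded on the half ball. No lower volume bound is needed. Hence the curvature of $Z$ and all its derivatives are bounded.

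Bochner's formula gives $\Delta_gV^2\ge6V^2$. The maximum principle on $Z_i$ shows that $V$ is bounded on $Z$. Comparison with $\cosh d(p,\cdot)$ then gives $V(p)^2\le C/\cosh d(p,\partial Z)$. Since $\nabla^2K=\mathrm{Rm}*K$, interpolation yields
$$V\to0\quad\text{and}\quad|\nabla K|\to0\qquad\text{at infinity in }Z. \tag{4.2}$$

At a zero of $K$ we have $|\nabla K|\ge1$. So the fixed set of $Z$ is compact. If $Z_i$ has a fixed disc, then this disc is connected and misses a fixed distant level of $x$, so all of it survives in $Z$. An isolated fixed point may survive or may escape to infinity.

**Lemma 4.2.** *Outside a compact subset of $Z$, $|\nabla K|\le CV$.*

*Proof.* We first bound a flux. On $Z_i$ the form $V^2\tau=\pm\frac12*(K^\flat\wedge dK^\flat)$ is smooth and closed, and it annihilates $K$. It is therefore $d\omega$ for an invariant function $\omega$, which is constant on the fixed set. Since $F=2V^{-3}\star d\omega$, the form $F$ has a constant sign on the level sets of $\omega$.

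For generic $c$, one of $\{\omega\ge c\}$ and $\{\omega\le c\}$ misses the fixed set. Stokes' theorem on its quotient gives
$$\int_{\{\omega=c\}/S^1}|F|\le\int_{\partial Z_i/S^1}|F|\le C . \tag{4.3}$$
The last bound follows from smooth convergence near the boundary. It holds also near a fixed circle in the boundary, because there $\eta$ is the angular form plus a smooth form. After normalizing the additive constants, the functions $\omega$ converge smoothly. So (4.3) holds for every compact regular piece of a level set in $Z$.

Suppose that $\rho=|\nabla K|/V$ is unbounded at infinity. By point selection there are $p_j\to\infty$ with $\rho_j=\rho(p_j)\to\infty$ and $\rho\le2\rho_j$ on $B(p_j,\rho_j^{-1/2})$. Put $\kappa_j=|\nabla K|(p_j)$. By (4.2), $\kappa_j\to0$.

Pull back $\rho_j^2g$ and $K/\kappa_j$ by $\exp_{p_j}$. They subconverge smoothly to Euclidean $\mathbb R^4$ and a Killing field $K_\infty$ with $|\nabla K_\infty|=1$ and $|K_\infty|\ge\frac12$. In suitable affine coordinates, such a field is a screw motion:
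$$K_\infty=\alpha\,\partial_3+\beta(z_1\partial_2-z_2\partial_1),\qquad\alpha\beta\ne0 .$$
Its potential $\omega$ is a nonzero multiple of $z_4$. On the disc $D=\{z_3=z_4=0,\ z_1^2+z_2^2\le1\}$, the function $|K_\infty|$ has a single critical point, a nondegenerate minimum, and is constant on the boundary. Moreover
$$\int_Dd\eta_\infty=\frac{2\pi\beta}{\alpha^2+\beta^2}\ne0.$$

For large $j$ there is thus a nearby disc $D_j=\{z_3=0,\ \omega=c_j,\ V\le v_j\}$, transverse to $K$, on which $V$ has a unique minimum. It projects onto a component of $\{\omega=c_j,\ V\le v_j\}/S^1$ as an orbifold covering. The minimum point is the only preimage of its image, so the degree is at most $m$.

The connection form of $K/\kappa_j$ is $\kappa_j\eta$. Hence the flux of $F$ through this component is at least $c/(m\kappa_j)$. This tends to infinity, contradicting (4.3). ∎

Consequently $|\nabla^kK|\le C_kV$ near infinity. By O'Neill's formula, the curvature of $q$ is bounded there, and so are $d\log V$, $\tau$, and all derivatives of these quantities.

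### 4.2. The optical distance

We first choose a strictly mean-convex outer boundary $S_0$ for the quotient. If there is no fixed disc, take $S_0=\partial Z/S^1$.

If there is a fixed disc, the boundary of $Z/S^1$ consists of two discs meeting at a right angle. One is $\partial Z/S^1$, which is strictly convex. The other is the fixed disc, which is totally geodesic. Choose a function $\psi$ without critical points on the fixed disc, and push that disc inward by $\epsilon e^{\lambda\psi}$. For large $\lambda$ and then small $\epsilon$, the linearized mean curvature shows that it becomes strictly mean-convex. Round the convex corner to obtain $S_0$.

In all cases $S_0$ is a sphere with at most two cone points. Let $Q$ be the part of $Z/S^1$ inside $S_0$, with the isolated fixed point removed if there is one. The *optical metric* $V^{-2}q$ is complete on $Q$, because $V$ is bounded and vanishes linearly at the fixed point.

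Let $t$ be the optical distance to $S_0$. It is proper, and $|\nabla t|=1/V$ almost everywhere. Unless we say otherwise, lengths, areas and volumes in $Q$ refer to $q$.

Suppose a surface moves with velocity $Vn$, where $n$ is its unit normal. Let $A$ be its second fundamental form and $H=\operatorname{div}n$. The first variation of $H$, together with (4.1), gives
$$\partial_t\Big(\frac HV\Big)=-|A|^2-\Big(\mathrm{Ric}_q-\frac{\nabla^2V}V+\frac{\Delta V}Vq\Big)(n,n)=-|A|^2-4|\tau|^2+2\tau(n)^2 .$$
The first equality is the static Raychaudhuri equation; compare [Br]. Therefore
$$\partial_t(H/V)\le-|A|^2-2|\tau|^2 . \tag{4.4}$$

For the inward normal, $H/V<0$ on $S_0$. Apply (4.4) along minimizing optical geodesics, with Calabi's barrier construction. At each point, $t$ then has a smooth upper barrier $\tilde t$ with
$$|\nabla\tilde t|=1/V,\qquad\operatorname{div}(V\nabla\tilde t)\le-c_0V,\qquad\nabla^2\tilde t\le C. \tag{4.5}$$
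Here $c_0>0$, and $C$ is locally uniform. So $\mu=-\operatorname{div}(V\nabla t)$ is a nonnegative measure. If $\chi$ decreases from $\chi(0)=1$ to zero and has compact support, then
$$\int_Q\chi(t)\,d\mu+\int_Q|\chi'(t)|\,V^{-1}=\operatorname{area}(S_0). \tag{4.6}$$
In particular, $\mu$ has finite mass.

**Lemma 4.3.** *Let $p_j\in Q$ tend to infinity in $Z/S^1$, with $\operatorname{vol}B(p_j,2)$ bounded below. Then a subsequence of $(Q,q,p_j)$ converges smoothly to a product $\mathbb R\times\Sigma$. Here $\Sigma$ is a complete connected orientable two-orbifold of finite area and curvature $-3$.*

*The functions $t_j=V(p_j)(t-t(p_j))$ converge in $W^{1,\infty}_{\rm loc}$ to a smooth function of the $\mathbb R$ coordinate with positive derivative.*

*Proof.* By orbifold compactness [KL], the spaces subconverge smoothly, together with $\tau$ and $V_j=V/V(p_j)$. The $t_j$ subconverge locally uniformly. Denote the limits again by $q,\tau,V,t$. They satisfy (4.1).

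The measures $-\operatorname{div}(V_j\nabla t_j)$ equal $\mu$, which has finite mass. So the limit satisfies $\operatorname{div}(V\nabla t)=0$, and $t$ is smooth.

Any limit of minimizing geodesics to $S_0$ is a curve along which $t$ decreases at unit optical speed. Hence $|\nabla t|=1/V$, and every such limit is a gradient line. This also proves that $\nabla t_j\to\nabla t$ locally uniformly, where defined. By (4.6) and the coarea formula, each level set of $t$ has area at most $\operatorname{area}(S_0)$.

The level sets are minimal and move with speed $V$. By (4.4), $A=0$ and $\tau=0$. So locally $q=V^2dt^2+\gamma$, with $\gamma$ independent of $t$. Let $\Sigma$ be a component of a level set, with Gauss curvature $\mathsf k$. It is complete, and the tangential part of (4.1) is
$$2\nabla_\gamma^2V=(\mathsf k+3)V\gamma . \tag{4.7}$$
This is the static near-horizon equation; compare [CRT].

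We claim that $V$ is constant on $\Sigma$. Otherwise, by (4.7), the gradient lines of $V|_\Sigma$ are geodesics. Along them $\gamma=dr^2+y(r)^2d\theta^2$, where $y=dV/dr>0$. Since $\mathsf k=-y''/y$, equation (4.7) becomes
$$y''=(3-2y'/V)\,y .$$
So $y$ has no local maximum on the maximal interval $I$ on which it is positive.

At a finite end of $I$, we have $y\to0$. The gradient lines through a short level arc are disjoint, so finite area gives $\int_Iy<\infty$. Thus $\liminf y=0$ at an infinite end as well. Hence $y$ does have a local maximum, a contradiction.

So $V$ is constant on the leaves, $\mathsf k=-3$, and the unit field $V\nabla t$ is parallel. Since $t$ increases strictly along its flow, the limit is $\mathbb R\times\Sigma$. ∎

### 4.3. Spheres around the cusps

**Lemma 4.4.** *There are closed connected two-suborbifolds $S_j\subset Q$, tending to infinity in $Z/S^1$, with the following properties.*

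- **(a)** *$S_j$ is a sphere with at most two cone points, and it is nonzero in $H_2(Q;\mathbb Q)$.*
- **(b)** *$\operatorname{area}(S_j)\le\operatorname{area}(S_0)$, and $\operatorname{area}(S_j\cap B(p,1))\le\operatorname{vol}B(p,2)$ for all $p\in S_j$.*
- **(c)** *In any limit as in Lemma 4.3 with $p_j\in S_j$, the $S_j$ converge locally in $C^1$, with multiplicity one, to a slice $\{0\}\times\Sigma$.*

*Proof.* **Smoothing.** Work on the compact set $\{t\le j+2\}$. Call a function *strictly 2-convex* if its Hessian has positive trace on every two-plane.

For large $\lambda$, the lower barriers $e^{-\lambda\tilde t}$ of $e^{-\lambda t}$ are uniformly strictly 2-convex. To see this, note that their Hessians are positive multiples of $\lambda\,d\tilde t^2-\nabla^2\tilde t$. The identity $|\nabla\tilde t|=1/V$ bounds $\nabla^2\tilde t(n,\cdot)$. So by (4.5), the trace on a plane at angle $\alpha$ to the level set is at least
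$$c\cos^2\alpha-C|\sin\alpha|+\lambda V^{-2}\sin^2\alpha,$$
which is uniformly positive for large $\lambda$.

Riemannian convolution at a small scale preserves this property [Wu]. Indeed, it averages compositions with maps that are $C^2$-close to the identity, and the Hessians of the barriers are bounded below. It also commutes with the local groups.

Apply it away from a neighborhood of $S_0$, where $t$ is already smooth. Then make a $C^2$-small perturbation to an orbifold Morse function with distinct critical values [Wa]. We obtain a strictly 2-convex function $f$ on $\{t\le j+1\}$, equal to $e^{-\lambda t}$ near $S_0$.

We take the approximation so fine that $\hat t=-\lambda^{-1}\log f$ has two properties. First, $|\hat t-t|\le1/j$. Second, $\nabla\hat t$ lies within $1/j$ of the convex hull of the values of $\nabla t$ at distance at most $1/j$. Fix a regular level $\{f=s_j\}$ on which $\hat t$ is close to $j$.

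**Topology of the levels.** We claim that every component of every regular level $\{f=s\}$, for $s_j\le s\le1$, is a sphere with at most two cone points. This holds at $s=1$.

By 2-convexity, all critical points have index 0 or 1. In particular $f$ has no interior maximum, so $\{f\ge s\}$ is connected. When $s$ decreases through a critical value, there are three possibilities.

1. The index is 0. A component disappears.
2. The index is 1, and a local group of order two reverses the negative direction. The underlying surface is unchanged and loses two cone points.
3. The index is 1, and the local group fixes the negative direction. A sphere is compressed along a disc with at most one cone point, and splits into two spheres.

Only the third case, with a cone point in the disc, needs an argument. Each new sphere then has at least one cone point, and together they have at most four.

Transplant $\{f\ge s\}$ to the ball $Z_i/S^1$. Since this set is connected and contains $S_0$, the two spheres have disjoint interiors. So one of them does not enclose the fixed point. That sphere meets each exceptional arc an even number of times, and hence has exactly two cone points. The other has at most two. This proves the claim.

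**Choice of $S_j$.** Fix a proper ray in $Q$ from $S_0$ to infinity in $Z/S^1$. It has intersection number $\pm1$ with $\{f=s_j\}$. Let $S_j$ be a component with nonzero intersection number. This gives (a). The $S_j$ are connected, leave every compact subset of $Q$, and meet the ray. So they tend to infinity in $Z/S^1$, and not to the fixed point.

The unit field $\nabla f/|\nabla f|$ has positive divergence away from finitely many points. The divergence theorem on $\{f\ge s_j\}$ gives
$$\int_{S_j}\zeta\le\int_{S_0}\zeta+\int_Q|\nabla\zeta|\qquad\text{for all Lipschitz }\zeta\ge0.$$
Taking $\zeta=1$, and then a cutoff between $B(p,1)$ and $B(p,2)$, proves (b).

Finally, $V(p_j)(\hat t-t(p_j))$ converges in $C^1_{\rm loc}$ to the limit function of Lemma 4.3. This proves (c). ∎

### 4.4. Discs of locally small area

Near infinity $q$ has bounded curvature. So there is $r_0\in(0,1)$ such that each orbifold exponential map $\exp_p:B(0,r_0)\subset\mathbb R^3\to Q$ pulls $q$ back to a smooth, nearly Euclidean metric. Suppose two such maps send points $z,z'$ of norm less than $r_0/4$ to the same regular point. Then they differ by an isometry between the balls of radius $r_0/4$ about $z$ and $z'$.

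Consider a loop of length less than $r_0/100$ in the regular part of $Q$. Call it *trivial* if it lifts to a closed loop near the origin of such a ball. This does not depend on the ball or on the lift. Coning off the lift and projecting gives a *small filling* of the loop. Any two small fillings differ by a boundary.

The next argument is modelled on Gromov's filling arguments [Gr].

**Lemma 4.5.** *There is $\epsilon>0$ with the following property. Let $D$ be a compact two-suborbifold near infinity that is a disc with at most one cone point, of order $k$. Put $k=1$ if there is none. Suppose*
$$\operatorname{length}(\partial D)\le\epsilon,\qquad \operatorname{area}(D\cap B(p,1))\le\epsilon\quad\text{for all }p\in D.$$
*Then $(\partial D)^k$ is trivial, and $kD$ differs from its small filling by a boundary.*

*Proof.* Triangulate $D$ very finely, with the cone point in the interior of a triangle. We may arrange that every triangle is bi-Lipschitz to an equilateral triangle of side $w$, with a constant depending only on $m$. Measure edge paths by $w$ times their number of edges.

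Fix $\ell>0$, small in terms of $r_0$ and $m$, and take $w\ll\ell$. Consider subdiscs that are unions of triangles and have boundary length at most $\ell$. Call such a subdisc *good* if the conclusion of the lemma holds for it. Single triangles are good.

Suppose an edge arc splits such a subdisc into two good ones. Then the subdisc is good. Indeed, one of the two parts has no cone point, so every lift of its boundary closes up. Attach these lifts along the lifts of the arc in the closed lift belonging to the other part. The result is the required closed lift, and the small fillings add.

Suppose there is a subdisc that is not good, and let $D'$ be one with the fewest triangles. Some arc of at most two edges splits $D'$. If $\partial D'$ had length less than $\ell/2$, both parts would be good. So its length is at least $\ell/2$.

Likewise, no path in $D'$ between two boundary vertices is shorter than both boundary arcs joining them. Otherwise some subarc would split $D'$ into two discs with shorter boundaries.

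Fix a vertex of $\partial D'$. For $s\le c\ell$, the level set at intrinsic distance $s$ from it must join the two boundary arcs leaving that vertex. By the previous paragraph, this level set has length at least $cs$. The coarea formula shows that $D'$ has area at least $c'\ell^2$ within a unit ball, where $c'=c'(m)>0$. This is impossible for small $\epsilon$.

So every such subdisc is good. For small $\epsilon$, this includes $D$ itself. ∎

### 4.5. Proof of Theorem 4.1

Take $\epsilon$ from Lemma 4.5 and $S_j$ from Lemma 4.4. Call a point $p$ *thin* if $\operatorname{vol}B(p,2)\le\epsilon$. By (b), the area hypothesis of Lemma 4.5 holds at the thin points of $S_j$.

**Case 1: for arbitrarily large $j$, all points of $S_j$ are thin.** Cut $S_j$ along a tiny circle into two discs, each with at most one cone point. By Lemma 4.5, $m$ times each disc is homologous to the small filling of the $m$-th power of that circle, with opposite signs. Hence $m[S_j]=0$, contradicting (a).

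**Case 2: for all large $j$, there is a point $p_j\in S_j$ that is not thin.** Pass to a limit $\mathbb R\times\Sigma$ at $p_j$. Truncate the cusps of $\Sigma$, if there are any, along horocycles of length less than $\epsilon/2$. Take them so far out that the ball of radius 2 about any point on or beyond them lies in the product of $\mathbb R$ with a standard cusp and has volume less than $\epsilon/2$.

By (c), $S_j$ contains a corresponding compact piece $T_j$. Its orbifold Euler characteristic is negative, because $\Sigma$ has curvature $-3$ and finite area. No $k$-th power of a boundary curve of $T_j$, for $1\le k\le m$, is trivial. Indeed, the curve has infinite order in the fundamental group of its unit neighborhood in $Q$.

Any non-thin points of $S_j\setminus T_j$ have distance from $p_j$ tending to infinity. If there are such points, pass to a subsequence and repeat the construction there. Areas of hyperbolic two-orbifolds are bounded below, so each new piece has a definite area. By (b), the process stops.

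We obtain finitely many disjoint pieces of negative orbifold Euler characteristic, whose complement in $S_j$ is thin. But $\chi_{\rm orb}(S_j)>0$ by (a). So some complementary component has nonempty boundary and $\chi_{\rm orb}>0$. It must be a disc with at most one cone point.

By Lemma 4.5, the $k$-th power of its boundary is trivial for some $k\le m$. But that boundary is one of the curves just shown to have no such power. This contradiction proves Theorem 4.1. ∎

## 5. Proofs of Theorems A and C

**Proof of Theorem A.** Both $B^4=\mathbb H^4$ and $S^1\times B^3=\mathbb H^4/\mathbb Z$ satisfy the assumptions of Section 3. Their hyperbolic metrics fill $G$-invariant metrics $h_0$ of positive scalar curvature.

A $G$-invariant conformal class has a $G$-invariant representative $h_1$, by averaging. Join $h_0$ to $h_1$ by a straight line. By Theorem 4.1 there are no cusp limits. Proposition 3.3 gives existence, and Proposition 3.1 gives compactness.

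Now let a non-round class on $S^3$ have a nonzero conformal Killing field. Its conformal group is compact by the Ferrand–Obata theorem, so it contains a circle. Every smooth circle action on $S^3$ is conjugate to a linear one [Or]. The conjugating diffeomorphism extends over $\bar B^4$ by Cerf's theorem. ∎

**Proof of the Corollary.** Apply Theorem A with $G=O(2)$ to $d\theta^2+\gamma$. An $O(2)$-invariant metric on $S^1\times B^3$ has the form $V^2d\theta^2+q$ with $V>0$. Its Einstein equations are the same as those of $-V^2dT^2+q$. ∎

**Proof of Theorem C.** By Perelman's work, $N$ is a connected sum of spherical space forms $S^3/\Gamma_a$ and copies of $S^1\times S^2$. We include the trivial group among the $\Gamma_a$, so that $n=\max|\Gamma_a|$.

Each summand is the quotient of a domain in $S^3$ by a finite or cyclic Möbius group. Conjugate these groups so that the complements of their fundamental domains lie in small disjoint round balls. By Klein combination, they generate a convex cocompact group $\hat\Gamma\cong\pi_1N$, with connected domain of discontinuity $\Omega$ and $\Omega/\hat\Gamma=N$. The Hausdorff dimension of the limit set tends to zero as the balls shrink. Once it is below $\frac12$, this conformal class on $N$ contains a metric $h_0$ of positive scalar curvature [Ny].

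Let $\Gamma\subset\hat\Gamma$ be a torsion-free normal subgroup of finite index. Put $X=\mathbb H^4/\Gamma$ and $G=\hat\Gamma/\Gamma$, so that $M/G=N$.

Let $h_1$ be any metric of positive scalar curvature on $N$. By Marques [Ma], the space of such metrics is path-connected modulo diffeomorphisms. So, after applying a diffeomorphism, we can join $h_0$ to $h_1$ through positive scalar curvature. Lift this path to $M$.

For boundary metrics near the path, (2.2) gives a uniform positive lower bound for the volume of every unit ball in every filling. A cusp limit is noncompact and has finite volume, so none exists. By Proposition 3.3, the lift of $h_1$ has a $G$-invariant filling $g$. The orbifold $(X,g)/G$ fills $(N,[h_1])$.

A subgroup of $\hat\Gamma$ of order $n$ fixes a point of $\mathbb H^4$ and injects into $G$. So some $p\in X$ has a $G$-orbit with at most $|G|/n$ points. Put
$$\phi=\max_{p'\in Gp}\phi_{p'} .$$
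This function is $G$-invariant and descends to $N$. As a maximum of subsolutions, it satisfies $-8\Delta\phi+R\phi\le6\phi^5$. By (2.1),
$$\int_N\phi^6\le\frac1{|G|}\sum_{p'\in Gp}\int_M\phi_{p'}^6\le\frac{2\pi^2}n .$$
Therefore $\mathcal Y(N,[h_1])\le6\big(\int_N\phi^6\big)^{2/3}\le n^{-2/3}\mathcal Y_0$. This proves the upper bound for $\sigma(N)$.

For the lower bound, the round metrics give $\sigma(S^3/\Gamma_a)\ge|\Gamma_a|^{-2/3}\mathcal Y_0$. Kobayashi [Ko] proved that $\sigma(S^1\times S^2)=\mathcal Y_0$, and that $\sigma(N_1\#N_2)\ge\min\{\sigma(N_1),\sigma(N_2)\}$ when both invariants are positive. Hence $\sigma(N)\ge n^{-2/3}\mathcal Y_0$. ∎
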